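# Partial regularity for stationary multivalued harmonic maps

Claude

*Autonomous unpublished manuscript*

*A stationary harmonic map from a domain in $\mathbb R^m$ to a compact manifold is continuous off a closed set of zero $(m-2)$-dimensional measure. This is the theorem of Evans and Bethuel. This article proves it for Almgren's $Q$-valued maps, for all $Q$, all $m$ and all compact targets. The same argument shows that continuous stationary solutions of the Bernoulli free boundary problem are Hölder continuous.*

The classical proofs of partial regularity [E], [B], [RS] rewrite the harmonic map equation so that its right hand side can be estimated by Hardy–BMO duality. A multivalued map has no global sheets to which this can be applied. Only symmetric functions of the sheets satisfy an equation. For a Euclidean target, continuity was proved very recently [D]. In that case the squared norm of the map is subharmonic, and a compact target offers no substitute.

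The proof given here deduces continuity from regularity at scales of small frequency, as Taubes [T] does for the renormalized limits of $PSL(2;\mathbb C)$ connections. Its central point is that a certain quantity falls well below its a priori bound at scales singled out by a monotonicity formula. The main result is Theorem 1.1, which is a case of Theorem 1.2. Theorem 1.3 is the application to free boundaries.

## 1. The regularity theorems

### a) Theorem 1.1

Let $X\subset\mathbb R^n$ be a smooth, compact submanifold without boundary. Write the equation for a single valued harmonic map to $X$ as $\Delta u=\mathrm{II}_u(Du,Du)$. Let $\mathcal A_Q(X)$ be the space of unordered $Q$-tuples in $X$, with Almgren's metric $\mathcal G$; see [Al], [DS].

A map $\mathbf u=\sum_i[\![u_i]\!]\in W^{1,2}(\Omega;\mathcal A_Q(X))$, $\Omega\subset\mathbb R^m$, is *stationary harmonic* if its Dirichlet energy is critical for variations of both the target and the domain. This means that

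$$\int\sum_i\Big(\langle Du_i,D(Y(x,u_i))\rangle+\langle \mathrm{II}_{u_i}(Du_i,Du_i),Y(x,u_i)\rangle\Big)=0\tag{1.1}$$

for all smooth $Y:\Omega\times\mathbb R^n\to\mathbb R^n$ with compact support, and that

$$\operatorname{div}\sum_i\big(|Du_i|^2I-2Du_i^TDu_i\big)=0.\tag{1.2}$$

**Theorem 1.1**: *Given $m\ge2$, $Q\ge1$ and $X$, there exist $\kappa>1$ and $\alpha\in(0,1)$ for which the following hold.*

- *If $\mathbf u$ is stationary harmonic on $B_r(x)$ and $r^{2-m}\int_{B_r(x)}|D\mathbf u|^2\le\kappa^{-1}$, then $\mathcal G(\mathbf u(y),\mathbf u(y'))\le\kappa(|y-y'|/r)^\alpha$ on $B_{r/2}(x)$.*
- *Every stationary harmonic map $\Omega\to\mathcal A_Q(X)$ is locally $\alpha$-Hölder continuous off a relatively closed set $Z$ with $\mathcal H^{m-2}(Z)=0$.*

### b) The general statement

Fix a Euclidean space $E$, a finite group $\Gamma\subset O(E)$ and $\Lambda\ge1$. A *stationary configuration* on $\Omega$ consists of a bounded measurable map $u:\Omega\to E$, a field $\xi\in L^2(\Omega;\operatorname{Hom}(\mathbb R^m,E))$, a measurable $f:\Omega\to E$ with $|f|\le\Lambda|\xi|^2$, and a bounded measurable function $q\ge0$. Two conditions are imposed.

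- If $F$ is a $\Gamma$-invariant $C^2$ function on $E$, then $F(u)\in W^{1,2}_{loc}$ and
$$\nabla F(u)=dF_u\circ\xi,\qquad \Delta F(u)=\sum_kD^2F_u(\xi_k,\xi_k)+dF_u(f).\tag{1.3}$$
- The tensor $T=(|\xi|^2+q)I-2\xi^T\xi$ has zero distributional divergence.

**Theorem 1.2**: *Given $m\ge2$, $E$, $\Gamma$ and $\Lambda$, there exist $\kappa>1$ and $\alpha\in(0,1)$ for which the following holds. If a stationary configuration on $B_1$ has $|u|\le1$, $\int|\xi|^2\le\kappa^{-1}$ and $q\le\kappa^{-1}$, then*
$$\operatorname{dist}(u(x),\Gamma u(y))\le\kappa|x-y|^\alpha\quad\text{for almost all }x,y\in B_{1/2}.$$

***Proof of Theorem 1.1***: Take $E=(\mathbb R^n)^Q$, with $\Gamma$ the group of permutations of the factors. Take $u=(u_i)$, $\xi=(Du_i)$, $f=(\mathrm{II}_{u_i}(Du_i,Du_i))$ and $q=0$. The measurable selections and the chain rule are those of [DS].

Putting $Y=\varphi(x)\nabla g(v)$ in (1.1) gives (1.3) for $F=\sum_ig(v_i)$. The functions that satisfy (1.3) form an algebra, because the product rule for $\Delta$ holds for bounded $W^{1,2}$ functions with Laplacian in $L^1$. This algebra is closed under local $C^2$ limits. The sums $\sum_ig(v_i)$ with $g$ polynomial generate all invariant polynomials [W, Chapter II], and these are dense in the invariant $C^2$ functions. Thus (1.3) holds.

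The first bullet now follows from Theorem 1.2 by scaling. The second follows from the first, since $r^{2-m}\int_{B_r(x)}|D\mathbf u|^2\to0$ for $\mathcal H^{m-2}$-almost every $x$. ∎

### c) The Bernoulli problem

**Theorem 1.3**: *Let $m\ge 2$ and let $u\in C^0(\Omega)\cap W^{1,2}_{loc}(\Omega)$ be real valued and harmonic where it is nonzero. Suppose that $(|\nabla u|^2+q)I-2\nabla u\otimes\nabla u$ is divergence free for some bounded function $q$. Then $u$ is locally Hölder continuous.*

***Proof of Theorem 1.3***: Add a constant to make $q\ge0$, and take $E=\mathbb R$, $\Gamma=\{\pm1\}$, $\xi=\nabla u$, $f=0$. If $F$ is even, then $F'(0)=0$. Test $\Delta u=0$ with $\varphi F'(\operatorname{sign}(u)(|u|-s)_+)$ and let $s\to0$. This gives (1.3).

In particular $\Delta u^2=2|\nabla u|^2$. By (2.3) below, $r^{2-m}\int_{B_r(x)}|\nabla u|^2\to0$ at every $x$. Theorem 1.2 therefore applies on a small ball about each point and shows that $|u|$ is Hölder continuous. So is $u$, since it vanishes somewhere between any two points where its signs differ. ∎

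Kriventsov and Weiss [KW] include Lipschitz continuity in their definition of a variational solution of the one-phase problem, and they conjecture that it does not follow from stationarity. Restrepo's preprint [Re] proves that a Hölder continuous function which meets the other conditions of their definition is Lipschitz. Theorem 1.3 removes the Hölder hypothesis. Granted Restrepo's theorem, the Lipschitz condition is thus redundant, contrary to the conjecture. Nothing else here depends on [Re].

### d) Earlier work

For $Q=1$, Theorem 1.1 is due to Evans [E] for spheres and Bethuel [B] in general; Rivière and Struwe [RS] gave another proof. Rivière's everywhere discontinuous examples [Ri] show that (1.2) cannot be dropped. For $Q>1$ and curved targets, partial regularity was known for energy minimizers, by Hirsch [Hi] and Hirsch, Stuvard and Valtorta [HSV]. The latter paper shows that even minimizers can be discontinuous when the target has nonpositive curvature.

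For stationary maps to $\mathcal A_Q(\mathbb R^n)$, continuity when $m=2$ is due to C.-C. Lin [Li], and Hölder continuity to Hirsch and Spolaor [HS]. Both follow Grüter's conformal method [G]. In higher dimensions, Bouafia, De Pauw and Wang [BDW] proved VMO regularity, and the preprint [D] proves Hölder continuity. That result also follows from Theorem 1.2 with $f=0$ and $q=0$, but it belongs to [D]. No result of [D] is used below, and I make no claim about how the two arguments compare. To my knowledge Theorem 1.1 is new for $Q>1$.

### e) An overview of the proof of Theorem 1.2

The danger is energy that gathers along codimension two strands, near which $u$ drifts like a small multiple of the logarithm of the distance. Hirsch and Spolaor [HS] use this behavior to build discontinuous solutions of the target equation alone. A Pohozaev identity excludes an isolated strand, since the radial and angular energies around it must balance. The difficulty is that a strand may be surrounded by smaller ones at every scale.

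Three features of the argument have counterparts in [T]:

- A Green's function identity converts energy bounds into pointwise control.
- At a good scale the field splits into a part fixed by a symmetry and a transverse part, and the transverse part is negligible.
- A quantity is then shown to be smaller than its a priori bound. In [T, Proposition 3.2] it is the curvature. In Proposition 4.1 it is the flux of $u$ out of a strand.

Continuity then follows, as in [T], from regularity at scales where the frequency is small. The frequency here is the ratio of scaled energy to squared amplitude.

Two further ingredients deal with the smaller strands. Proposition 3.4 shows that their stress is almost nonnegative, so it cannot hide the imbalance. Lemma 4.2 controls the bending of the main strand.

Other borrowed tools are the passage from pinching to flatness [L], [CN], [NV], the comparison of tilt with height [A], the clustering of sheets [DS], the truncation estimate [BG], and the use of a convex function to find a scale of small energy [GH].

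### f) Table of contents and conventions

1. The regularity theorems
2. Integral identities and test functions
3. Cubes, flatness and positivity
4. Small flux
5. An improved energy bound
6. Continuity

The case $m=2$ follows from $m=3$ by adding a variable on which nothing depends. From now on $m\ge3$ and $|u|\le1$.

The symbol $c_0$ denotes a number greater than 1 that depends only on $m,E,\Gamma,\Lambda$; it may grow from line to line. A *small* number is one less than a suitable $c_0^{-1}$. The symbol $\chi$ denotes a fixed smooth, nonincreasing function that is 1 on $[0,1]$ and 0 on $[2,\infty)$. The integral of a function $h$ over a set $A$ is written $h(A)$. A bar over an integral sign denotes an average.

## 2. Integral identities and test functions

### a) Identities

Put $S=\xi^T\xi+(m-2)^{-1}qI$ and $e=\operatorname{tr}S$. Then
$$T=eI-2S,\qquad 0\le S\le eI,\qquad|\xi|^2\le e\le|\xi|^2+3q.$$
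The equation $\operatorname{div}T=0$ can be tested against Lipschitz vector fields with compact support. Radial fields give the usual monotonicity formula for $\Theta(y,r)=r^{2-m}e(B_r(y))$:

$$\Theta(y,r_2)-\Theta(y,r_1)=2\int_{B_{r_2}(y)\setminus B_{r_1}(y)}|x-y|^{-m}S(x-y,x-y)\,dx.\tag{2.1}$$

Rescaling the domain by $r$ multiplies $\xi$ by $r$, multiplies $f$ and $q$ by $r^2$, and preserves $\Theta$. Dividing $u$ by $\lambda$ divides $q$ by $\lambda^2$ and replaces $\Lambda$ by $\lambda\Lambda$.

If $w$ and $\Delta w$ are integrable, then

$$s\frac d{ds}\,\overline{\int}_{B_s(y)}w=\frac{s^{2-m}}{2|B_1|}\int_{B_s(y)}\Big(1-\frac{|x-y|^2}{s^2}\Big)\Delta w.\tag{2.2}$$

Define the *potential* $V(y)=\sum_{j\ge0}\Theta(y,2^{-j})$. It dominates $c_0^{-1}\int_{B_1(y)}|x-y|^{2-m}e$. Integrating (2.2) gives two facts.

$$\begin{aligned}&\bullet\ \text{If }|\Delta w|\le e,\text{ then }\Big|w(y)-\overline{\int}_{B_1(y)}w\Big|\le c_0V(y)\text{ for almost every }y.\\&\bullet\ \text{If }0\le w\le\lambda^2\text{ and }\Delta w\ge|\xi|^2\text{ on }B_r(y),\text{ then }\sum_{j\ge1}(2^{-j}r)^{2-m}\int_{B_{2^{-j}r}(y)}|\xi|^2\le c_0\lambda^2.\end{aligned}\tag{2.3}$$

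Given an $(m-2)$-plane $\Pi$ through the origin, write $x=t+z$ with $t\in\Pi$ and $z\perp\Pi$. Put $\rho=|z|$, and let $\operatorname{tr}_\Pi S$ be the trace of $S$ on $\Pi$. The trace of $T$ on $\Pi^\perp$ is $2\operatorname{tr}_\Pi S$.

**Lemma 2.1**: $\int_{B_r}\rho^2e\le2r^2\int_{B_r}\operatorname{tr}_\Pi S+3\int_{B_r}S(x,x)$.

***Proof of Lemma 2.1***: The test field $(r^2-|x|^2)_+z$ gives
$$\int_{B_r}\rho^2e=\int_{B_r}(r^2-|x|^2)\operatorname{tr}_\Pi S+2\int_{B_r}S(z,x).$$
Now use $2S(z,x)=2S(x,x)-2S(t,x)\le3S(x,x)+r^2\operatorname{tr}_\Pi S$. ∎

**Lemma 2.2**: *For each ball $B$ of radius $r$ there is $P\in E$ with $\int_B\operatorname{dist}(u,\Gamma P)^2\le c_0r^2\int_B|\xi|^2$.*

***Proof of Lemma 2.2***: Mollification and (1.3) show that each function $\operatorname{dist}(u,\Gamma v)$ is in $W^{1,2}$, with gradient at most $|\xi|$. Its difference quotient between $x,y\in B$ is therefore at most $c_0(\mathcal M(x)+\mathcal M(y))$ almost everywhere, where $\mathcal M$ is the maximal function of $1_B|\xi|$. Taking the supremum over a countable dense set of $v$ bounds $\operatorname{dist}(u(x),\Gamma u(y))/|x-y|$ in the same way. Square, integrate, and take $P=u(y)$ for a suitable $y$. ∎

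### b) Functions on the target

Call $(p,R)\in E\times(0,1]$ *admissible* if distinct points of $\Gamma p$ are at least $10R$ apart.

**Lemma 2.3**: *Given $P\in E$ and $\sigma\in(0,1]$, there is an admissible $(p,R)$ with $c_0^{-1}\sigma\le R\le\sigma$ and $|p-P|\le R/10$.*

***Proof of Lemma 2.3***: For some $R=1000^{-k}\sigma$ with $0\le k\le|\Gamma|$, none of the numbers $|\gamma P-P|$ lies in $(R/10,20R]$. The elements with $|\gamma P-P|\le R/10$ then form a subgroup. Let $p$ be the average of $P$ over it. Any other element moves $p$ by at least $20R-R/5$. ∎

Fix an admissible pair. Let $\Gamma_p$ be the stabilizer of $p$, and $\pi$ the orthogonal projection to its fixed subspace. Three invariant functions are needed.

*Part 1*: Put $W=R^2\int_0^{d^2/R^2}\chi$ with $d=\operatorname{dist}(\cdot,\Gamma p)$, and $w=W(u)$. Then $W\le d^2$, with equality where $d\le R$. Also $|dW|\le c_0R$. By (1.3),

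$$|\Delta w|\le c_0|\xi|^2,\qquad\text{and}\qquad\Delta w\ge|\xi|^2\ \text{ where }w<R^2,\text{ provided }R\Lambda\le\tfrac12.\tag{2.4}$$

*Part 2*: For $\sigma\in(0,1]$ define
$$e^\sigma=\sum_{\gamma\in\Gamma}1_{\{|\gamma u-u|\le2\sigma\}}|\gamma\xi-\xi|^2,\qquad F_\sigma(v)=\sum_{\gamma\in\Gamma}\sigma\big(\sigma^2+|\gamma v-v|^2\big)^{1/2}.$$
Note that $e^\sigma\le c_0e$. The function $F_\sigma$ is invariant and convex. The Hessian of $\sigma(\sigma^2+|y|^2)^{1/2}$ is at least $5^{-3/2}$ where $|y|\le2\sigma$. So on the unit ball

$$F_\sigma+|dF_\sigma|\le c_0\sigma,\qquad\sum_kD^2F_\sigma(\xi_k,\xi_k)\ge\tfrac1{12}e^\sigma.\tag{2.5}$$

*Part 3*: Let $A$ be the invariant map that equals $\chi(|v-p|/R)\,\pi(v-p)$ on $B_{2R}(p)$ and vanishes off the translates of this ball. Put $a=A(u)$. Then $|\nabla_va|\le c_0|\xi v|$ for all $v\in\mathbb R^m$, and $|\Delta a|\le c_0R^{-1}e$. If $R\le\sigma$, then wherever $w<R^2$,

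$$|\xi v|^2\le|\nabla_va|^2+e^\sigma\ \text{ for unit vectors }v,\qquad|\xi|^2\le|\nabla a|^2+e^\sigma.\tag{2.6}$$

To see this at a given point, apply an element of $\Gamma$ to $(u,\xi)$ so that $|u-p|<R$. This changes none of the terms. Then $\nabla a=\pi\xi$, and each $\gamma\in\Gamma_p$ moves $u$ by at most $2\sigma$. Finally, $\sum_{\gamma\in\Gamma_p}|\gamma\xi-\xi|^2=2|\Gamma_p|\,|\xi-\pi\xi|^2$.

## 3. Cubes, flatness and positivity

Throughout this section the configuration is defined on $B_4$, and $e(B_4)\le\varepsilon$ with $\varepsilon$ small.

### a) Heavy and light cubes

Fix an odd integer $k\ge256\sqrt m$. Consider the $k^m$ translates of the dyadic grid by the vectors in $k^{-1}\mathbb Z^m\cap[0,1)^m$. Write the side of a cube $C$ from these grids as $16r$ and its center as $x_C$. Since 2 is invertible modulo $k$, every point is within $r/32$ of the center of a cube of each size. Each point lies in at most $k^m$ cubes of a given size.

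Put $L=20\sqrt m$, and fix a dyadic $r_0\le(100L)^{-1}$. Only cubes with $r\le r_0$ and $x_C\in B_3$ are considered. Call $C$ *heavy* if
$$\Theta(x_C,r/4)>4^{-m}\,\Theta(x_C,2Lr),$$
and *light* otherwise. The *level* of a heavy cube is the power of two $N$ with $N\le\Theta(x_C,2Lr)<2N$. By (2.1), $N\le c_0\varepsilon$. The *pinching* of a heavy cube is
$$\eta_1(C)=N^{-2}r^{2-2m}\int_{B_{r/4}(x_C)}e(y)\int_{B_{Lr}(y)}S_x(x-y,x-y)\,dx\,dy.$$

**Lemma 3.1**: *For each $y$, the sum of $\Theta(x_C,r/16)$ over the light cubes with $y\in B_{r/16}(x_C)$ is at most $c_0\varepsilon$.*

***Proof of Lemma 3.1***: For such a cube, inclusions of balls give $\Theta(x_C,r/16)\le c_0\Theta(y,r/8)$ and $\Theta(y,r/8)\le\frac1{16}\Theta(y,4Lr)$. So the summand is at most $c_0(\Theta(y,4Lr)-\Theta(y,r/8))$. By (2.1) these differences sum to at most $c_0\varepsilon$. ∎

**Lemma 3.2**: *If $\mathcal C$ is a family of heavy cubes of one level $N$, then*
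$$\sum_{\mathcal C}\eta_1(C)\,Nr^{m-2}\le c_0\,e\Big(\bigcup_{\mathcal C}B_{r/4}(x_C)\Big).$$

***Proof of Lemma 3.2***: Fix $y$ in the union. Let $\bar r$ be the largest $r$ among the cubes of $\mathcal C$ with $y\in B_{r/4}(x_C)$. By (2.1),
$$\sum_{r\le\bar r\text{ dyadic}}r^{-m}\int_{B_{Lr}(y)}S(x-y,x-y)\le c_0\int_{B_{L\bar r}(y)}|x-y|^{-m}S(x-y,x-y)\le c_0\Theta(y,L\bar r)\le c_0N.$$
Multiply by $N^{-1}e(y)$ and integrate. ∎

**Lemma 3.3**: *Let $C$ be heavy of level $N$, and rescale so that $r=1$. There are a point of $B_{1/4}(x_C)$, now taken as the origin, and an $(m-2)$-plane $\Pi$ through it such that*
$$\int_{B_{L-1}}\big(S(x,x)+\operatorname{tr}_\Pi S+\rho^2e\big)\le c_0N\eta_1(C).$$
*The ball $B_{L-1}$ contains the concentric double $2C$.*

***Proof of Lemma 3.3***: Let $G$ be the set of $y\in B_{1/4}(x_C)$ with $\int_{B_L(y)}S(x-y,x-y)\le c_0N\eta_1(C)$. Since $C$ is heavy, Chebyshev's inequality gives $e(G)\ge c_0^{-1}N$.

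By (2.1), a ball of radius $s\le1$ centered in $B_1(x_C)$ has energy at most $c_0Ns^{m-2}$. So the part of $B_{1/4}(x_C)$ within distance $s$ of an affine space of dimension at most $m-3$ has energy at most $c_0Ns$. One can therefore choose $y_0,\dots,y_{m-2}\in G$, each at distance at least $c_0^{-1}$ from the affine span of its predecessors.

Take $y_0$ as the origin, and let $\Pi$ be the span of the other points. Writing $y_i=x-(x-y_i)$ bounds $\int_{B_{L-1}}S(y_i,y_i)$, and hence $\int_{B_{L-1}}\operatorname{tr}_\Pi S$. Lemma 2.1 bounds the last term. ∎

### b) The stress where the potential is large

**Proposition 3.4**: *There is a constant $c_1\le c_0$ for which the following holds. Let $\mathcal A\subset B_1$ be a Borel set and $\mathcal A^+$ its $\varepsilon$-neighborhood. Then there is a Lipschitz function $\Phi$ with values in $[0,1]$ such that:*

- *The volume of $\{\Phi>0\}$ is at most $c_0\varepsilon^{10}$.*
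- *$e(\{y\in\mathcal A:V(y)>c_1\varepsilon^{1/2},\ \Phi(y)<1\})\le c_0\varepsilon^{1/4}e(\mathcal A^+)$.*
- *If $H$ is a field of nonnegative symmetric matrices with $|H|\le1$ and Lipschitz constant at most $\varepsilon^{-1}$, then $\int\Phi\langle T,H\rangle\ge-c_0\varepsilon^{1/8}e(\mathcal A^+)$.*

***Proof of Proposition 3.4***: Consider the heavy cubes with $r\le N^{10}$ for which $B_{r/16}(x_C)$ meets $\mathcal A$. For these, $B_{r/4}(x_C)\subset\mathcal A^+$. Call such a cube *thin* if $\eta_1(C)\le N^{1/4}$ and *thick* otherwise. The proof has three steps.

*Step 1*: Let $V'$ be the sum over thick cubes of $N\,1_{B_{r/16}(x_C)}$. By Lemma 3.2,
$$\int V'e\le c_0\sum_NN^{3/4}e(\mathcal A^+)\le c_0\varepsilon^{3/4}e(\mathcal A^+).$$
So $V'\le\varepsilon^{1/2}$ off a set of energy at most $c_0\varepsilon^{1/4}e(\mathcal A^+)$.

Suppose that $y\in\mathcal A$ lies in $B_{r/4}(x_C)$ for no thin cube. For each dyadic $r\le r_0$ choose a cube with $|y-x_C|\le r/32$, so that $\Theta(y,r/32)\le c_0\Theta(x_C,r/16)$. The contributions to $V(y)$ are then as follows.

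- The boundedly many larger scales and the light cubes give at most $c_0\varepsilon$, by Lemma 3.1.
- The heavy cubes with $r>N^{10}$ give at most $c_0\sum_NN|\ln N|\le c_0\varepsilon^{1/2}$.
- The thick cubes give at most $c_0V'(y)$.

Thus, for a suitable $c_1$, the balls $B_{r/4}(x_C)$ of the thin cubes cover $\mathcal A\cap\{V>c_1\varepsilon^{1/2}\}$, apart from a set of energy at most $c_0\varepsilon^{1/4}e(\mathcal A^+)$. After enlarging $c_0$, finitely many of them suffice.

*Step 2*: Vitali's lemma selects from this finite family disjoint balls $B_{r_j/4}(x_j)$, with $r_1\ge r_2\ge\cdots$, whose triples cover the family. Let $N_j$ be their levels. Since the cubes are heavy,
$$\sum_jN_jr_j^{m-2}\le c_0e(\mathcal A^+).\tag{3.1}$$
Put $\psi_j=\min(1,(2-|x-x_j|/r_j)_+)$. Let $\Phi_j=\max(\psi_1,\dots,\psi_j)$ and $\Phi_0=0$, and let $\Phi$ be the last $\Phi_j$. The second bullet follows from Step 1. The first follows from (3.1) and $r_j\le N_j^{10}$.

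Write $\Phi=\sum\varphi_j$ with $\varphi_j=\Phi_j-\Phi_{j-1}$. Then $0\le\varphi_j\le\psi_j$. Because the radii decrease, $|\nabla\varphi_j|\le2/r_j$.

*Step 3*: Fix $j$ and use the coordinates and the plane of Lemma 3.3. Write a constant unit vector as $v=v'+v''$ with $v'\in\Pi$ and $v''\perp\Pi$. Pointwise,
$$T(v',v')\ge-2\operatorname{tr}_\Pi S,\qquad|T(v',v'')|\le2(e\operatorname{tr}_\Pi S)^{1/2}.$$
The test field $\varphi_j\langle z,v''\rangle v''$ gives $|\int\varphi_jT(v'',v'')|\le c_0\int_C\rho e$. By Lemma 3.3 and thinness, in the original scale,
$$\int\varphi_jT(v,v)\ge-c_0N_j^{1/8}\,N_jr_j^{m-2}.$$
The same bound holds for $\int\varphi_j\langle T,H(x_j)\rangle$, since $H(x_j)\ge0$. Replacing $H(x_j)$ by $H$ costs at most $c_0r_j\varepsilon^{-1}N_jr_j^{m-2}$, and $r_j\le c_0\varepsilon^{10}$. Sum over $j$ and use (3.1). ∎

## 4. Small flux

In this section and the next, the configuration is defined on $B_4$, with $q\le1$ and $e(B_4)\le\varepsilon$ small. Fix $\delta=1/(100m)$. Call a function $b\in W^{1,2}(B_4)$ *controlled* if $|\nabla_vb|\le|\xi v|$ for all $v$ and $|\Delta b|\le e$.

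### a) The statement

For a cube $C$ put $\tau(C)=\min_\Pi(\operatorname{tr}_\Pi S)(C)$, the minimum being over all $(m-2)$-planes. Given $\sigma$, put
$$\Psi(C)=\big(e(C)\tau(C)\big)^{1/2}+\big(e(C)e^\sigma(C)\big)^{1/2},\qquad D_J(C)=\Psi(C)-\sum_{C'}\Psi(C'),$$
where $C'$ runs over the subcubes of $C$ that are $J$ generations smaller. The function $\tau$ is superadditive. By Cauchy–Schwarz, so is each term of $\Psi$. Hence $D_J\ge0$.

For a heavy cube of level $N$, take $\sigma=N^{8\delta}$ and define
$$\eta(C)=\eta_1(C)+r^{1/2}+(Nr^{m-2})^{-1}\sum_{J\ge1}J^{-3}D_J(C).$$
The *flux* $\operatorname{Fl}(C)$ of a controlled function $b$ is the supremum of $r^{2-m}|\int\psi\Delta b|$ over the functions $\psi$ supported in $B_{r/16}(x_C)$ with $|\nabla\psi|\le1/r$.

**Proposition 4.1**: *If $C$ is heavy of level $N$, then $\operatorname{Fl}(C)^2\le c_0N^\delta\cdot N\eta(C)$.*

The factor $N^\delta$ is the gain on which the rest of the paper depends.

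### b) What $D_J$ controls

**Lemma 4.2**: *Suppose that $e(C)>0$ and that $\Pi$ attains $\tau(C)$. Let $S^\times$ be the block of $S$ that pairs $\Pi$ with $\Pi^\perp$, and put $\phi=e^\sigma(C)/e(C)$. Then:*

- *$\sum_{C'}|S^\times(C')|^2/e(C')\le c_0D_J(C)\,(\tau(C)/e(C))^{1/2}$.*
- *If $K$ is a union of cubes $C'$, then $e^\sigma(K)\le2\phi\,e(K)+4\phi^{1/2}D_J(C)$.*

Cubes $C'$ with zero energy are omitted from the sum.

***Proof of Lemma 4.2***: Let $v'\in\Pi$ and $v''\perp\Pi$ be unit vectors, and put $s=S(C')(v',v'')$. Rotate $\Pi$ in the plane of $v'$ and $v''$ through the angle $\vartheta=-s/(2e(C'))$. The trace of $S(C')$ changes by at most $s\sin2\vartheta+e(C')\vartheta^2\le-s^2/(2e(C'))$. Therefore
$$|S^\times(C')|^2/e(C')\le c_0\big((\operatorname{tr}_\Pi S)(C')-\tau(C')\big).$$
The right hand sides add up to $c_0(\tau(C)-\sum\tau(C'))$. By Cauchy–Schwarz,
$$e(C)^{1/2}\Big(\tau(C)^{1/2}-\big(\textstyle\sum\tau(C')\big)^{1/2}\Big)\le D_J(C).$$
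Multiplying by $2(\tau(C)/e(C))^{1/2}$ gives the first bullet.

For the second, let $\mathbf x$ and $\mathbf y$ be the vectors with entries $e(C')^{1/2}$ and $e^\sigma(C')^{1/2}$. Then
$$|\mathbf y-\phi^{1/2}\mathbf x|^2=2\phi^{1/2}\big(|\mathbf x||\mathbf y|-\langle\mathbf x,\mathbf y\rangle\big)\le2\phi^{1/2}D_J(C).$$
Restrict to the entries that belong to $K$ and use the triangle inequality. ∎

### c) Proof of Proposition 4.1

Write $\eta=\eta(C)$ and $\nu=N^\delta$, so that $\sigma=\nu^8$. Put $\rho_0=\nu^2$. The bound $|\Delta b|\le e$ gives $\operatorname{Fl}(C)\le c_0N$, which suffices if $\eta\ge N/\nu$. So assume $\eta<N/\nu$. The proof has five parts.

*Part 1*: This part collects the available bounds. Rescale so that $r=1$, with the origin given by Lemma 3.3. Then $B_4\subset C$, and $c_0^{-1}N\le e(C)\le e(2C)\le c_0N$. The rescaled $q$ is at most $\eta^4$, and so at most $N^2\eta$.

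With $\rho$ measured from the plane of Lemma 3.3,
$$\int_{2C}|\xi|\le\Big(\int_{2C}(\rho^2+N)e\Big)^{1/2}\Big(\int_{2C}\frac1{\rho^2+N}\Big)^{1/2}\le c_0\big(N^2\nu^{-1}|\ln N|\big)^{1/2}\le c_0N/\nu.$$
By (2.5), $\Delta F_\sigma(u)\ge\frac1{12}e^\sigma-c_0\sigma e$ and $|\nabla F_\sigma(u)|\le c_0\sigma|\xi|$. Test the first inequality with a cutoff function that is 1 on $C$ and is supported in $2C$. The result is $e^\sigma(C)\le c_0\sigma N/\nu$, that is,
$$\phi\le c_0\nu^7.\tag{4.1}$$

From now on, $\Pi$ is a plane through the origin that attains $\tau(C)$, and $t,z,\rho$ refer to it. Lemmas 3.3 and 2.1 and the definition of $\eta$ give
$$\tau(C)+\int_{B_4}\rho^2e\le c_0N\eta,\qquad\int_{B_4}\rho e\le c_0N\eta^{1/2},\qquad D_J(C)\le J^3N\eta.\tag{4.2}$$
Put $\mathcal A=B_1\cap\{\rho\ge\rho_0\}$ and $\mathcal A'=B_2\cap\{\rho\ge\rho_0/2\}$. Then
$$e(\mathcal A')\le c_0\nu^{-4}N\eta.\tag{4.3}$$

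Choose $J\le c_0|\ln N|$ so that the cubes $C'$ that meet $\mathcal A$ lie in $\mathcal A'$. The second bullet of Lemma 4.2 and (4.1)–(4.3) give
$$e^\sigma(\mathcal A)\le c_0\big(\nu^3+\nu^{7/2}|\ln N|^3\big)N\eta\le c_0\nu N\eta.\tag{4.4}$$

*Part 2*: This part is the Pohozaev identity. Let $U$ be the function of $\rho$ with $U(0)=U'(0)=0$ and $U''=\chi(\rho/\rho_0)$. Let $\theta$ be the unit angular vector field in $\Pi^\perp$. Then
$$D^2U=U''I_{\Pi^\perp}+\omega\,\theta\otimes\theta,\qquad\omega=U'/\rho-U''.$$
The following are immediate:

- $|\nabla U|\le\min(\rho,2\rho_0)$.
- $0\le\omega\le\min(1,2\rho_0/\rho)$, and $\omega=0$ for $\rho\le\rho_0$.
- $\omega\ge\frac14$ for $2\rho_0\le\rho\le4\rho_0$.

Fix a smooth cutoff function $\beta=\beta_1(t)\beta_2(z)$ with values in $[0,1]$ and support in $B_1$, where $\beta_1=1$ for $|t|\le\frac12$ and $\beta_2=1$ for $\rho\le\frac14$. The test field $\beta\nabla U$ gives
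$$\int\beta\big(2U''\operatorname{tr}_\Pi S+\omega T(\theta,\theta)\big)=-\int T(\nabla U,\nabla_z\beta)+2\int S(\nabla U,\nabla_t\beta).$$
The term with $U''$ is nonnegative. The first integral on the right is supported where $\rho\ge\frac14$, so its size is at most $c_0\rho_0N\eta$.

For the last integral, choose $J\le c_0|\ln\eta|$ so that the cubes $C'$ have side at most $\eta$. The tensor $\nabla U\otimes\nabla_t\beta$ is bounded by $c_0\rho$ and has Lipschitz constant at most $c_0$. Freezing it at the center of each $C'$ costs at most
$$c_0\eta\int_C(e\operatorname{tr}_\Pi S)^{1/2}\le c_0N\eta^{3/2}.$$
By Cauchy–Schwarz, Lemma 4.2 and (4.2), what remains is at most
$$c_0\Big(\sum_{C'}\frac{|S^\times(C')|^2}{e(C')}\Big)^{1/2}\Big(\int_{B_2}(\rho^2+\eta^2)e\Big)^{1/2}\le c_0J^{3/2}\eta^{1/4}N\eta.$$
Since $\eta\le N^{1/2}$, these bounds give
$$\int\beta\omega\,T(\theta,\theta)\le c_0\nu N\eta.\tag{4.5}$$

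*Part 3*: This part removes the smaller strands. Apply Proposition 3.4 to the rescaled configuration on $B_4$, with $\varepsilon=c_0N$ and the set $\mathcal A$. Then $\mathcal A^+\subset\mathcal A'$. The field $H=\beta\omega\,\theta\otimes\theta$ has Lipschitz constant at most $c_0/\rho_0$, so it is allowed. Let $\mathcal A_0$ be the part of $\mathcal A$ where $V\le c_1\varepsilon^{1/2}$. Since $N^{1/8}\nu^{-4}\le\nu$, (4.3) and (4.5) give
$$\int\beta\omega(1-\Phi)T(\theta,\theta)\le c_0\nu N\eta,\qquad\int_{\mathcal A\setminus\mathcal A_0}(1-\Phi)e\le c_0\nu N\eta.\tag{4.6}$$

*Part 4*: This part shows that there is little angular energy on $\mathcal A_0$:
$$\int_{\mathcal A_0}\beta\omega\,S(\theta,\theta)\le c_0\nu N\eta.\tag{4.7}$$
There are four steps.

*Step 1*: Take $P$ from Lemma 2.2 for $B_2$, and take $(p,R)$ from Lemma 2.3 for $P$ and $\sigma$. For $x\in B_1$, the average of $w$ over $B_1(x)$ is at most $R^2/50+c_0N$. By (2.3) and (2.4), almost everywhere on $\mathcal A_0$,
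$$w\le R^2/50+c_0N^{1/2}<R^2,$$
since $R\ge c_0^{-1}N^{8\delta}$. By (2.6), $S(\theta,\theta)\le|\nabla_\theta a|^2+e^\sigma+q$ there. In view of (4.4) and $q\le N^2\eta$, it remains to bound $\int_{\mathcal A_0}\beta\omega|\nabla_\theta a|^2$.

On $B_2$ write $a=h+a_1+a_2$. Here $a_1$ and $a_2$ are the Newtonian potentials of the restrictions of $\Delta a$ to $B_2\setminus\mathcal A'$ and to $\mathcal A'$, and $h$ is harmonic. Recall that $|\Delta a|\le c_0\sigma^{-1}e$.

*Step 2*: Let $\partial_\theta=\rho\nabla_\theta$ be the generator of rotations about $\Pi$. If $j$ denotes the rotation of $\Pi^\perp$ by a right angle, then $\langle jz(x),x-y\rangle=-\langle j(z(x)-z(y)),z(y)\rangle$. The Newtonian potential $v$ of a function $\mu$ therefore obeys
$$|\partial_\theta v|(x)\le c_0\int\rho(y)\,|x-y|^{1-m}|\mu(y)|\,dy.\tag{4.8}$$
Points of $\mathcal A$ have distance at least $\rho_0/2$ from $B_2\setminus\mathcal A'$. So (4.2) and (4.8) give, on $\mathcal A$,
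$$|\nabla_\theta a_1|^2\le c_0\rho_0^{-2m}\sigma^{-2}N^2\eta=c_0\nu^{-4m-16}N\cdot N\eta\le c_0\nu N\eta.$$

*Step 3*: By (4.8), the $L^1(B_2)$ norm of $\partial_\theta(a_1+a_2)$ is at most $c_0\sigma^{-1}N\eta^{1/2}\le c_0(N\eta)^{1/2}$. That of $\partial_\theta a$ is at most $c_0\int_{B_2}\rho|\xi|\le c_0(N\eta)^{1/2}$. The function $\partial_\theta h$ is harmonic and vanishes on $\Pi$. Hence $|\nabla_\theta h|\le c_0(N\eta)^{1/2}$ on $B_1$. Since $\int\beta\omega\le c_0\rho_0$,
$$\int\beta\omega|\nabla_\theta h|^2\le c_0\nu^2N\eta.$$

*Step 4*: The Newtonian potential $v$ of a compactly supported $\mu\in L^1$ satisfies $\int_{\{|v|<\lambda\}}|\nabla v|^2\le\lambda\int|\mu|$. For smooth $\mu$, this follows by testing with the truncation of $v$ at $\pm\lambda$. The general case follows by approximation and Fatou's lemma.

On $\mathcal A_0$ one has $|a_2|\le c_0\sigma^{-1}(V+N)\le c_0\sigma^{-1}N^{1/2}$. Apply the inequality to each component of $a_2$ and use (4.3):
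$$\int_{\mathcal A_0}|\nabla a_2|^2\le c_0\sigma^{-2}N^{1/2}\nu^{-4}N\eta=c_0\nu^{-20}N^{1/2}\cdot N\eta\le c_0\nu N\eta.$$
This proves (4.7).

*Part 5*: Since $e=T(\theta,\theta)+2S(\theta,\theta)$, the bounds (4.6) and (4.7) give
$$\int\beta\omega(1-\Phi)e\le c_0\nu N\eta.\tag{4.9}$$

Let $\psi$ be a test function for the flux. It is supported in $B_{1/2}$. Put $\tilde\psi(t,z)=\psi(t,0)\chi(\rho/2\rho_0)$. Then $|\psi-\tilde\psi|\le c_0\rho/\rho_0$, and so
$$\Big|\int(\psi-\tilde\psi)\Delta b\Big|\le c_0\nu^{-2}N\eta^{1/2}\le c_0(\nu N\eta)^{1/2}.$$

Next, $\int\tilde\psi\Delta b=-\int\langle\nabla\tilde\psi,\nabla b\rangle$, and the support of $\tilde\psi$ has volume at most $c_0\rho_0^2$. The derivatives along $\Pi$ thus contribute at most $c_0\rho_0\tau(C)^{1/2}\le c_0\nu^2(N\eta)^{1/2}$.

The derivatives normal to $\Pi$ contribute at most $c_0\rho_0^{-1}\int_\Sigma e^{1/2}$, where $\Sigma=\{|t|\le\frac12,\ 2\rho_0\le\rho\le4\rho_0\}$. On $\Sigma$ one has $\beta\omega\ge\frac14$. By (4.9) and Cauchy–Schwarz, the part of $\Sigma$ where $\Phi=0$ contributes at most $c_0(\nu N\eta)^{1/2}$. The rest of $\Sigma$ has volume at most $c_0N^{10}$, so by (4.3) it contributes at most $c_0\nu^{-4}N^5(N\eta)^{1/2}$.

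Adding these bounds gives $|\int\psi\Delta b|\le c_0(\nu N\eta)^{1/2}$. ∎

## 5. An improved energy bound

Write $\mathcal E=e(B_4)\le\varepsilon$.

### a) Controlled functions

**Proposition 5.1**: *If $b$ is controlled, then $\int_{B_1}|\nabla b|^2\le c_0\varepsilon^\delta\mathcal E+c_0\big(\int_{B_2}|b|\big)^2$.*

***Proof of Proposition 5.1***: The proof has two steps.

*Step 1*: Put $\mu=\zeta\Delta b$, where $\zeta$ is a cutoff function that is 1 on $B_{3/2}$ and is supported in $B_2$. Let $v$ be the Newtonian potential of $\mu$. Then $b-v$ is harmonic on $B_{3/2}$, and its gradient on $B_1$ is at most $c_0(\int_{B_2}|b|+\mathcal E)$. Since $\mathcal E^2\le\varepsilon\mathcal E$, it suffices to bound $\|\nabla v\|_2^2$.

Fix a smooth $\varphi\ge0$ with integral 1 and support in $B_{1/32}$, and put $\varphi_r=r^{-m}\varphi(\cdot/r)$. The Fourier transform of $\varphi$ has modulus at least $\frac12$ on the unit ball. Use Plancherel's theorem on dyadic shells, and use $|\hat\mu|\le c_0\mathcal E$ and $m\ge3$ for the low frequencies. This gives
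$$\|\nabla v\|_2^2\le c_0\mathcal E^2+c_0\sum_{r\le r_0\text{ dyadic}}r^2\|\mu*\varphi_r\|_2^2.$$
If $|x-x_C|\le r/32$, then $|\mu*\varphi_r|(x)\le c_0r^{-2}\operatorname{Fl}(C)$. So the last sum is at most $c_0\sum_Cr^{m-2}\operatorname{Fl}(C)^2$.

*Step 2*: For any cube,
$$r^{m-2}\operatorname{Fl}(C)^2\le c_0\,\Theta(x_C,r/16)\,e(B_{r/16}(x_C)).$$
By Lemma 3.1, the light cubes contribute at most $c_0\varepsilon\mathcal E$.

Now fix a level $N$, and with it $\sigma$. Then
$$\sum_{C\text{ of level }N}\eta(C)\,Nr^{m-2}\le c_0\mathcal E.\tag{5.1}$$
For the term $\eta_1$ this is Lemma 3.2. For the term $r^{1/2}$, the heavy cubes of one size satisfy $\sum Nr^{m-2}\le c_0\mathcal E$, and $\sum_rr^{1/2}$ converges. For the last term, sum $D_J$ over all subcubes of the largest cubes that meet $B_3$ in one grid. This sum telescopes to at most $c_0J\mathcal E$, and $\sum J^{-2}$ converges.

By Proposition 4.1 and (5.1), the cubes of level $N$ contribute at most $c_0N^\delta\mathcal E$. Sum over the dyadic $N\le c_0\varepsilon$. ∎

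### b) The energy far from the mean value

**Proposition 5.2**: *Given $R,\epsilon_1\in(0,1]$, the following holds when $\varepsilon$ is sufficiently small in terms of $R$, $\epsilon_1$ and $c_0$. If $P$ is given by Lemma 2.2 for $B_4$, then*
$$\int_{B_1\cap\{\operatorname{dist}(u,\Gamma P)\ge R\}}|\xi|^2\le\epsilon_1\mathcal E.$$

***Proof of Proposition 5.2***: The set $\mathcal X=\{\operatorname{dist}(u,\Gamma P)\ge R/4\}$ has volume at most $c_0R^{-2}\mathcal E$. Let $K$ be the set of $v$ with $|v|\le1$ and $\operatorname{dist}(v,\Gamma P)\ge R$.

Fix $s\le R/10$. Applying Lemma 2.3 to a net in $K$ gives at most $c_0s^{-\dim E}$ admissible pairs $(p_i,R_i)$, with $c_0^{-1}s\le R_i\le s$ and $\operatorname{dist}(p_i,K)\le R_i/10$, whose balls $B_{R_i}(p_i)$ cover $K$. The corresponding maps $a_i$ vanish off $\mathcal X$, and the components of $c_0^{-1}sa_i$ are controlled. By Proposition 5.1,
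$$\int_{B_1}|\nabla a_i|^2\le c_0\big(s^{-2}\varepsilon^\delta+R^{-4}\varepsilon\big)\mathcal E.$$

Choose a smooth invariant function $\zeta:E\to[0,1]$ that is 1 on $K$ and 0 within distance $R/4$ of $\Gamma P$, with $R|d\zeta|+R^2|D^2\zeta|\le c_0$. By (2.5),
$$\Delta\big((\zeta F_s)(u)\big)\ge\tfrac1{12}\zeta(u)e^s-c_0sR^{-2}e.$$
The function $(\zeta F_s)(u)$ is at most $c_0s$ and vanishes off $\mathcal X$. Test with a cutoff function that is 1 on $B_1$, and move both derivatives onto it. This gives $\int_{B_1}\zeta(u)e^s\le c_0sR^{-2}\mathcal E$.

By (2.6), $|\xi|^2\le\sum_i|\nabla a_i|^2+e^s$ wherever $u\in K$. The integral in question is therefore at most
$$c_0\big(sR^{-2}+s^{-\dim E}(s^{-2}\varepsilon^\delta+R^{-4}\varepsilon)\big)\mathcal E.$$
Choose $s$ first and then $\varepsilon$. ∎

## 6. Continuity

### a) Small energy forces small oscillation

Fix $\sigma_0=1/(2\Lambda)$.

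**Proposition 6.1**: *There is $\varepsilon_0>0$, depending only on $m,E,\Gamma,\Lambda$, for which the following holds. Suppose that a configuration on $B_4$ has $|u|\le1$, $e(B_4)\le\varepsilon_0$ and $q\le\varepsilon_0$. Then there is an admissible $(p,R)$ with $R\le\sigma_0$ and $\operatorname{dist}(u,\Gamma p)<R$ almost everywhere on $B_1$.*

***Proof of Proposition 6.1***: Take $P$ from Lemma 2.2 for $B_4$. Take $(p,R)$ from Lemma 2.3 for $P$ and $\sigma_0$; thus $R\ge c_0^{-1}$. Fix $y\in B_1$, and let $M(r)$ be the average of $w$ over $B_r(y)$. Then $M(\frac12)\le R^2/50+c_0\varepsilon_0\le R^2/8$.

Suppose that $M$ takes the value $R^2/4$ on $(0,\frac12)$, and let $r_*$ be the largest radius at which it does. For $r\in[r_*,\frac12]$, let $P_r$ be given by Lemma 2.2 for $B_{4r}(y)$. Since $\Theta(y,4r)\le\varepsilon_0$,
$$W(P_r)\le M(r)+c_0\varepsilon_0^{1/2}\le R^2/3.$$
Hence $\operatorname{dist}(u,\Gamma P_r)\ge R/3$ wherever $w\ge R^2$.

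Fix $\epsilon_1>0$. If $\varepsilon_0$ is small enough, Proposition 5.2 applies to the rescaling of $B_{4r}(y)$. With (2.2) and (2.4) it gives
$$rM'(r)\ge c_0^{-1}\Theta(y,r/2)-c_0\varepsilon_0r^2-c_0\epsilon_1\Theta(y,4r),$$
where $c_0$ does not depend on $\epsilon_1$. Take $\epsilon_1=c_0^{-2}$ and integrate against $dr/r$ over $[r_*,\frac12]$. The first term absorbs the third, apart from a contribution of at most $c_0\varepsilon_0$ from radii between $\frac14$ and 2. So
$$M(r_*)\le M(\tfrac12)+c_0\varepsilon_0<R^2/4,$$
a contradiction. Thus $M(r)<R^2/4$ for all $r\le\frac12$, and $w\le R^2/4$ almost everywhere on $B_1$. ∎

### b) Proof of Theorem 1.2

Decrease $\varepsilon_0$ so that Proposition 6.1 holds for every subgroup of $\Gamma$. The proof has two parts.

*Part 1*: Suppose that $(p,R)$ is admissible and that $\operatorname{dist}(u,\Gamma p)<R$ on a ball. Choose a measurable $\gamma(x)\in\Gamma$ with $|\gamma u-p|<R$. Then $(\gamma u-p,\gamma\xi,\gamma f,q)$ is a stationary configuration on this ball for the group $\Gamma_p$.

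Indeed, $T$ is unchanged. A $\Gamma_p$-invariant function of $v-p$ can be multiplied by $\chi(|v-p|/R)$ and extended to a $\Gamma$-invariant function, and this gives (1.3). Call this operation *recentering*.

*Part 2*: Fix $y\in B_{1/2}$. If $\kappa$ is large, Proposition 6.1 applies to the rescaling of $B_{1/2}(y)$. After recentering, the configuration satisfies
$$|u|\le\lambda\ \text{ on }B_r(y),\qquad\lambda\le\sigma_0,\qquad r^2\sup q\le\lambda^2,\tag{6.1}$$
with $r=\frac18$ and $\lambda=\sigma_0$.

Suppose that (6.1) holds for some $r$ and $\lambda$, and some subgroup of $\Gamma$. Then $\Delta|u|^2\ge(2-2\Lambda\lambda)|\xi|^2\ge|\xi|^2$. The second bullet of (2.3) and the bound on $q$ give $\sum_{j\ge1}\Theta(y,2^{-j}r)\le c_0\lambda^2$. By monotonicity, the frequency obeys
$$\lambda^{-2}\Theta(y,2^{-J}r)\le c_0/J.$$

There is thus a fixed $\vartheta\in(0,\frac18]$ such that Proposition 6.1 applies to $u/\lambda$ on the rescaling of $B_{4\vartheta r}(y)$. Recenter again. Since $\sigma_0\le\frac12$, (6.1) now holds with $(\vartheta r,\lambda/2)$ in place of $(r,\lambda)$.

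At each stage the group shrinks or stays the same, and the point subtracted is fixed by the new group. So after $k$ stages there is a point $p_k\in E$ such that the original map satisfies $\operatorname{dist}(u,\Gamma p_k)\le2^{-k}$ almost everywhere on $B_{\vartheta^k/8}(y)$. This holds for all $k\ge0$ and all $y\in B_{1/2}$. Theorem 1.2 follows with $\alpha=\ln2/|\ln\vartheta|$. ∎
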